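\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\coker}{\operatorname{coker}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\FP}{\operatorname{FP}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cR}{{\mathcal R}}

\begin{document}

\baselineskip=17pt

\title[Mod $p$ $\ell^2$-Betti numbers and measure equivalence]{Mod $p$ $\ell^2$-Betti numbers of virtually special groups as an invariant of measure equivalence}
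\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gaboriau's proportionality theorem in positive characteristic for virtually special groups: their $\ell^2$-Betti numbers over a field scale with the index of any measure coupling. It follows that virtual algebraic fibring over a field is a measure equivalence invariant of these groups. The main step is to extend invariant Sylvester rank functions to crossed products by free groups. This gives a substitute for the von Neumann trace for every probability measure preserving action of a right-angled Artin group.
\end{abstract}

\maketitle

\section{Introduction}

Much of the usefulness of $\ell^2$-Betti numbers comes from two invariance principles. Their vanishing is preserved by coarse equivalence. This goes back to Gromov~\cite{gromov} and Pansu~\cite{pansu}, and Sauer and Schr\"odl~\cite{sauer-schroedl} proved it for all unimodular locally compact second countable groups. Their values are preserved, up to a common factor, by measure equivalence. This is a theorem of Gaboriau~\cite{gaboriau}. Both principles depend on Hilbert spaces, and hence on characteristic zero.

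For many groups there are now $\ell^2$-Betti numbers $\beta_n^K(G)$ over an arbitrary field $K$. They agree with the classical ones for $K=\Q$, but for $K=\F_p$ they carry more information. They govern the growth of mod $p$ homology in finite covers~\cite{aos2,fhl} and they decide virtual algebraic fibring~\cite{kielak,fisher}. Their definition uses a division ring built from the subgroup structure of $G$, and nothing in it suggests that they depend only on the measure equivalence class. We show that they do.

Throughout, groups and fields are countable. We call a group \emph{virtually special} if a subgroup of finite index embeds in a finitely generated right-angled Artin group. Examples are finitely generated Coxeter groups and hyperbolic groups acting geometrically on CAT(0) cube complexes~\cite{haglund-wise,agol2}. Virtually special groups are virtually RFRS (residually finite rationally solvable)~\cite{agol1}, and $\beta_n^K$ is defined for all virtually RFRS groups. A \emph{measure coupling} of $G$ and $H$ is a non-zero standard measure space $(\Omega,m)$ with commuting measure preserving actions of $G$ and $H$, each of which has a Borel fundamental domain of finite measure.

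\begin{thm}\label{thm: main}
Let $K$ be a field and $n\ge 1$. Let $G$ be a virtually special group and $H$ a virtually RFRS group, both of type $\FP_n(K)$. If $(\Omega,m)$ is a measure coupling of $G$ and $H$, then
\[
\frac{\beta_k^K(G)}{m(\Omega/G)}=\frac{\beta_k^K(H)}{m(\Omega/H)}\qquad\text{for all } k\le n.
\]
In particular, $\beta_k^K(G)$ vanishes if and only if $\beta_k^K(H)$ does.
\end{thm}

The coupling is not assumed to be integrable, ergodic or sofic. The theorem applies, for instance, to lattices in the same locally compact second countable group, uniform or not. An inequality holds without any assumption on the second group.

\begin{thm}\label{thm: morse}
Let $G$ be a virtually special group of type $\FP_n(K)$, $n\ge1$, and let $(\Omega,m)$ be a measure coupling of $G$ with an arbitrary group $H$. If $K$ has a resolution by countably generated free $KH$-modules whose $n$-th term has rank $r$, then
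\[
\frac{\beta_n^K(G)}{m(\Omega/G)}\le\frac{r}{m(\Omega/H)}.
\]
\end{thm}

A group \emph{virtually $\FP_n(K)$-fibres} if a subgroup of finite index maps onto $\Z$ with kernel of type $\FP_n(K)$.

\begin{cor}\label{cor: fibring}
Let $G$ be a virtually special group of type $\FP_n(K)$, $n\ge 1$. If $G$ is measure equivalent to some group that virtually $\FP_n(K)$-fibres, then $G$ virtually $\FP_n(K)$-fibres.
\end{cor}

The right-angled Artin group $A_L$ of a finite flag complex $L$ satisfies $\beta_n^K(A_L)=\dim_K\widetilde H_{n-1}(L;K)$~\cite{aos1,fhl}. So if $A_L$ and $A_{L'}$ are measure equivalent, then the reduced Betti numbers of $L$ and $L'$ are proportional over all fields, with one constant. Take for $L$ any flag triangulation of the projective plane. All classical $\ell^2$-Betti numbers of $A_L$ vanish, so Gaboriau's theorem imposes no constraint on the index of a coupling. But $\beta_3^{\F_2}(A_L)=1$. Hence every coupling of $A_L$ with itself has index one, and $A_L$ is not measure equivalent to any group with a two-dimensional classifying space.

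For a subgroup $G$ of a right-angled Artin group with a finite classifying space, $\beta_n^K(G)$ is the infimum of $\dim_KH_n(G_1;K)/[G:G_1]$ over the subgroups $G_1$ of finite index~\cite{aos2}. For such groups, Theorem~\ref{thm: main} says that this measure of mod $p$ homology growth is proportional under measure equivalence.

We do not prove invariance under general coarse equivalences, which would be the literal analogue of~\cite{sauer-schroedl}. See Remark~\ref{rem: limits}.

\subsubsection*{Previous results on invariance}
In characteristic zero, Theorems~\ref{thm: main} and~\ref{thm: morse} follow from Gaboriau's work~\cite{gaboriau}, and Corollary~\ref{cor: fibring} follows by combining it with the theorems of Kielak~\cite{kielak} and Fisher~\cite{fisher}. Sauer~\cite{sauer-groupoids} reproved Gaboriau's theorem by homological algebra over the ring of an orbit equivalence relation. Our last section follows that strategy.

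In positive characteristic, Li, L\"oh, Moraschini, Sauer and Uschold~\cite{llmsu} bound homology growth from above by dynamical invariants, and they compare these invariants under bounded orbit equivalence. Horbez and Huang~\cite{horbez-huang} classify the right-angled Artin groups with finite outer automorphism group up to measure equivalence, by geometric methods. We know of no earlier proportionality theorem for mod $p$ $\ell^2$-Betti numbers.

What has been missing in characteristic $p$ is a dimension theory for an arbitrary action. We construct one from an extension theorem for Sylvester rank functions (Theorem~\ref{thm: extension}). For amenable extensions such a theorem is due to Jiang and Li~\cite{jiang-li}. Our proof for free groups combines two known ideas. One is Crawley-Boevey's description of rank functions as additive functions on a functor category~\cite{crawley-boevey}. The other is Bowen's $f$-invariant~\cite{bowen}, of which we use a linear version; for addition formulas for it see~\cite{bowen-gutman}.

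\subsubsection*{Structure of the paper}
In Section~\ref{sec: rank} we recall rank functions and the numbers $\beta_n^K$. We show there that a rank function on a suitable crossed product has no choice but to compute these numbers. In Section~\ref{sec: free} we prove that such rank functions exist for virtually special groups. Section~\ref{sec: ME} contains the proofs of the results above and explains where the method stops.

\section{Rank functions and $\ell^2$-Betti numbers over a field}\label{sec: rank}

\begin{defn}
A \emph{(Sylvester) rank function} on a unital ring $S$ assigns a number $\rk(a)\ge0$ to every matrix $a$ over $S$, such that $\rk(0)=0$, $\rk(1)=1$ and
\begin{equation}\label{eq: axioms}
\rk(ab)\le\min\{\rk a,\rk b\},\qquad
\rk\begin{pmatrix}a&c\\0&b\end{pmatrix}\ge\rk a+\rk b,
\end{equation}
with equality in the second formula if $c=0$.
\end{defn}

These axioms imply $\rk(a+b)\le\rk a+\rk b$, and they imply that multiplication by invertible matrices preserves the rank. There is an equivalent description by modules~\cite[Chapter~7]{schofield}. If $M$ is the cokernel of a map $S^k\to S^l$ with matrix $a$, put $\dim M=l-\rk a$. This sets up a bijection between rank functions and non-negative isomorphism invariants of finitely presented modules with $\dim S=1$ and $\dim(M\oplus M')=\dim M+\dim M'$ such that
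\begin{equation}\label{eq: sylvester}
\dim M_3\le\dim M_2\le\dim M_1+\dim M_3
\end{equation}
whenever $M_1\to M_2\to M_3\to0$ is exact. One may use left or right modules.

Let $G$ be a RFRS group. Such a group is residually finite, and its subgroups are again RFRS. The group algebra $KG$ embeds in a canonical division ring $\cD_G$, its \emph{Hughes-free} division ring of fractions~\cite{jaikin}. We need two of its properties; see~\cite{graeter,jaikin,fisher}.
\begin{enumerate}
\item[(D1)] For $G_1\le G$, the division subring generated by $KG_1$ is $\cD_{G_1}$. If $G_1$ has finite index and $G=\bigsqcup_iG_1g_i$, then $\cD_G=\bigoplus_i\cD_{G_1}g_i$.
\item[(D2)] If $\varphi\colon G\to\Z$ is onto with kernel $N$, then the inclusion of $KG$ in the division ring $\cD_N((t))$ of skew Laurent series extends to $\cD_G$.
\end{enumerate}

\begin{defn}
The \emph{$n$-th $\ell^2$-Betti number of $G$ over $K$} is
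\[\beta_n^K(G)=\dim_{\cD_G}H_n(G;\cD_G).\]
If $G$ has a RFRS subgroup $G_1$ of finite index, we put $\beta_n^K(G)=\beta_n^K(G_1)/[G:G_1]$. By (D1) this does not depend on $G_1$.
\end{defn}

For $\varphi$ as in (D2), the \emph{Novikov ring} $\widehat{KG}^{\varphi}\subset\cD_N((t))$ consists of the series $x=\sum_{l\ge l_0}x_l$ in which each $x_l\in KG$ is supported on $\varphi^{-1}(l)$. If $G=\bigsqcup_{i=1}^qG_1g_i$, we define the ring homomorphism $\res\colon KG\to M_q(KG_1)$ by $g_ia=\sum_j\res(a)_{ij}g_j$, and we apply it entrywise to matrices. The following results are due to Kielak~\cite{kielak} for $K=\Q$ (part (2) for $n=1$) and to Fisher~\cite{fisher} in general. Part~(1) is the case of a two-term complex of their theorem on Novikov homology, which is in Section~5 of both papers.

\begin{thm}\label{thm: kielak}
Let $G$ be an infinite finitely generated RFRS group.
\begin{enumerate}
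\item If a square matrix $a$ over $KG$ is invertible over $\cD_G$, then there are a subgroup $G_1$ of finite index and an epimorphism $\varphi\colon G_1\to\Z$ such that $\res(a)$ is invertible over $\widehat{KG_1}^{\varphi}$.
\item If $G$ is of type $\FP_n(K)$, then $G$ virtually $\FP_n(K)$-fibres if and only if $\beta_k^K(G)=0$ for all $k\le n$.
\end{enumerate}
\end{thm}

Let $G$ act on a standard probability space $(X,\mu)$, preserving $\mu$. Let $\cA(X)$ be the ring of measurable functions $X\to K$ with finitely many values, modulo null sets. A rank function on the crossed product $\cA(X)\rtimes G$ is \emph{adapted} if $\rk(1_U)=\mu(U)$ for all measurable $U\subset X$. We write $\widehat G$ for the profinite completion with its Haar measure.

\begin{prop}\label{prop: unique}
Let $G$ be an infinite finitely generated RFRS group, and assume that the action on $X$ has $\widehat G$ as a factor. Then every adapted rank function on $\cA(X)\rtimes G$ satisfies $\rk(a)=\rank_{\cD_G}(a)$ for all matrices $a$ over $KG$.
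\end{prop}

\begin{proof}
Let $r=\rank_{\cD_G}(a)$, which we may assume to be positive. After permuting rows and columns, the upper left $r\times r$ block of $a$ is invertible over $\cD_G$. Choose $G_1$ and $\varphi$ for this block by Theorem~\ref{thm: kielak}, and put $q=[G:G_1]$ and $b=\res(a)$.

By (D1) the rank of $b$ over $\cD_{G_1}$ is $qr$. Its upper left block $b_{11}$ of size $qr$ is invertible over the Novikov ring. By (D2) the Schur complement $b_{22}-b_{21}b_{11}^{-1}b_{12}$ vanishes. So over $\widehat{KG_1}^{\varphi}$ we have
\begin{equation}\label{eq: factorisation}
b=\begin{pmatrix}1\\ b_{21}b_{11}^{-1}\end{pmatrix}\begin{pmatrix}b_{11}&b_{12}\end{pmatrix},\qquad b_{11}b_{11}^{-1}=1,
\end{equation}
and the inner size of both products is $qr$.

Let $U\subset X$ be the preimage of the closure of $G_1$ in $\widehat G$. It has measure $1/q$. The row $w=(g_i^{-1}1_U)_i$ and the column $w'=(1_Ug_i)_i$ satisfy $ww'=1$, and $w'xw=1_U\res(x)$ for $x\in KG$. Hence $\rk(a)=\rk(1_Ub)$.

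Let $k\ge1$. The subgroup $\varphi^{-1}(k\Z)$ gives a partition of $U$ into sets $U_j$, $j\in\Z/k$, of equal measure with $gU_j=U_{j+\varphi(g)}$ for $g\in G_1$. For a matrix $x=\sum_lx_l$ over the Novikov ring, define the matrix
\[x^{(k)}=\sum_{0\le i,j<k}1_{U_i}\,x_{i-j}\,1_{U_j}\]
over $\cA(X)\rtimes G$. Suppose that $x_l$ and $y_l$ vanish for $l<-c$. Then
\[(xy)^{(k)}-x^{(k)}y^{(k)}=\sum_{0\le i,j<k}\ \sum_{l\notin[0,k)}1_{U_i}\,x_{i-l}\,y_{l-j}\,1_{U_j}.\]
A non-zero term with $l<0$ has $j<c$, and one with $l\ge k$ has $i\ge k-c$. Since $\rk$ is adapted, this difference has rank $O(1/k)$. Similarly, if $b_l=0$ for $|l|>c$, then $(1_Ub-b^{(k)})1_{U_j}=0$ for $c\le j<k-c$. So $1_Ub-b^{(k)}$ has rank $O(1/k)$ as well.

We apply this to~\eqref{eq: factorisation}. The matrix $1_U\cdot I_{qr}$ has rank $r$. The first identity shows that, up to an error of rank $O(1/k)$, the matrix $1_Ub$ factors through $1_U\cdot I_{qr}$. The second shows that, up to such an error, $1_U\cdot I_{qr}$ factors through the submatrix $1_Ub_{11}$ of $1_Ub$. Letting $k\to\infty$ gives $\rk(1_Ub)=r$.
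\end{proof}

\section{Rank functions on crossed products by free groups}\label{sec: free}

\begin{thm}\label{thm: extension}
Let $S$ be a unital ring with a rank function $\rk$. Let $F$ be a free group with basis $\Sigma$, acting on $S$ by automorphisms that preserve $\rk$. Then $\rk$ extends to a rank function on $S\rtimes F$. The extension is invariant under every automorphism of $S\rtimes F$ that permutes $\Sigma$ and restricts to a rank preserving automorphism of $S$.
\end{thm}

The function $\dim$ associated with $\rk$ need not be additive on short exact sequences. We first repair this by enlarging the ring, following~\cite{crawley-boevey}.

For a matrix $a$ over $S$, let $M_a$ be the right $S$-module it presents. Consider
\[\Lambda=\bigoplus_{a,b}\Hom_S(M_a,M_b).\]
This is a ring under composition, with local units formed from the identities $e_a$ of the $M_a$. We write $e$ for the idempotent given by the $1\times1$ zero matrix, so $e\Lambda e=S$. Automorphisms of $S$ act on matrices, and therefore on $\Lambda$, and they fix $e$. All $\Lambda$-modules are left modules $V$ with $\Lambda V=V$.

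\begin{lem}\label{lem: length}
There is a function $\lambda$ from $\Lambda$-modules to $[0,\infty]$ with the following properties.
\begin{enumerate}
\item It is additive on short exact sequences and finite on finitely generated modules.
\item $\lambda(V)$ is the supremum of $\lambda$ over the finitely generated submodules of $V$.
\item $\lambda(\Lambda e\otimes_SP)=\dim P$ for every finitely presented left $S$-module $P$.
\item It is invariant under twisting by rank preserving automorphisms of $S$.
\end{enumerate}
\end{lem}

\begin{proof}
A homomorphism $\Lambda e_b\to\Lambda e_a$ is right multiplication by some $f\colon M_a\to M_b$. If $\coker f\cong M_c$, its kernel is isomorphic to $\Lambda e_c$. Moreover $\Lambda e_a\oplus\Lambda e_b\cong\Lambda e_{a\oplus b}$. Thus finitely generated submodules of finitely presented modules are finitely presented, and every finitely presented module $P$ has a projective resolution
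\[0\to\Lambda e_c\to\Lambda e_b\to\Lambda e_a\to P\to0.\]
We put $\lambda(P)=\dim M_a-\dim M_b+\dim M_c$, which is non-negative by~\eqref{eq: sylvester}. Since $\Lambda e_a$ determines $M_a$ up to isomorphism, Schanuel's lemma and the horseshoe lemma show that $\lambda$ is well defined and additive on finitely presented modules.

Let $a$ be an $l\times k$ matrix and take $f=a\colon S^k\to S^l$. Then $P=\Lambda e\otimes_S(S^k/S^la)$, and $\lambda(P)=k-l+(l-\rk a)=k-\rk a$. This is~(3).

For a finitely generated module $V$, let $\lambda(V)$ be the infimum of $\lambda(P)$ over all finitely presented $P$ that map onto $V$. Suppose that $V=P/N$, where $P$ is finitely presented and $N$ is a directed union of finitely generated submodules $N_i$. An epimorphism from a finitely presented module onto $V$ lifts to an epimorphism onto some $P/N_i$. Hence
\begin{equation}\label{eq: limit}
\lambda(V)=\inf_i\lambda(P/N_i).
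\end{equation}
If $W\subset V$ is finitely generated, choose a finitely generated $P_1\subset P$ that maps onto $W$. Applying~\eqref{eq: limit} to the three terms of
\[0\to P_1/(P_1\cap N_i)\to P/N_i\to P/(P_1+N_i)\to0\]
gives $\lambda(V)=\lambda(W)+\lambda(V/W)$. We may therefore define $\lambda$ on all modules by~(2).

For arbitrary $W\subset V$, formula~\eqref{eq: limit} shows that $\lambda(V/W)$ is the infimum of $\lambda(V/W')$ over the finitely generated $W'\subset W$. So additivity holds whenever the middle term is finitely generated. The general case follows by taking the supremum over the finitely generated submodules of the middle term. Property~(4) is clear from the construction.
\end{proof}

Put $R=\Lambda\rtimes F$, so that $eRe=S\rtimes F$. Let $Q$ be a finitely generated $R$-module. If $V\subset Q$ is a $\Lambda$-submodule and $g\in F$, then $gV$ is a $\Lambda$-submodule with $\lambda(gV)=\lambda(V)$. We call $V$ a \emph{generator} if it is finitely generated over $\Lambda$ and $Q=\sum_{g\in F}gV$.

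\begin{defn}
For a generator $V$ of $Q$ we set
\[\Phi(V)=\lambda(V)-\sum_{s\in\Sigma}\lambda(V\cap sV),\]
and we define $\chi(Q)=\inf_V\Phi(V)\in[-\infty,\infty)$.
\end{defn}

Consider the Cayley tree of $F$ with edges $\{g,sg\}$, $s\in\Sigma$. By a \emph{subtree} we mean a finite subtree $T$ containing $1$, and we write $V_T=\sum_{g\in T}gV$. The next lemma is the linear counterpart of Bowen's splitting argument~\cite{bowen}.

\begin{lem}\label{lem: splitting}
For every generator $V$, the numbers $\Phi(V_T)$ decrease to $\chi(Q)$ as $T$ increases. Consequently:
\begin{enumerate}
\item $\chi(Q\oplus Q')=\chi(Q)+\chi(Q')$;
\item $\chi(R\otimes_\Lambda V)=\lambda(V)$ for every finitely generated $\Lambda$-module $V$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $V$ be any generator, let $W\subset V$ be finitely generated, and let $s\in\Sigma^{\pm1}$. We call $V'=V+sW$ a \emph{splitting} of $V$. The module $V'\cap sV'$ contains $(V\cap sV)+sW$. Since $sW\subset sV$, we have
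\[\bigl((V\cap sV)+sW\bigr)/(V\cap sV)\cong sW/(sW\cap V)\cong V'/V.\]
So $\lambda(V\cap sV)=\lambda(V\cap s^{-1}V)$ increases by at least as much as $\lambda(V)$ does. No other term of the sum decreases. Thus $\Phi(V')\le\Phi(V)$.

If $V\subset V''$ are generators, then $V''+V_T$ arises from $V''$ by splittings, by adding the vertices of $T$ one at a time. In the same way, $V_{T'}$ arises from $V_T$ by splittings if $T\subset T'$. So $\Phi(V_T)$ decreases. Given another generator $V'$, choose $T'$ and then $T$ with $V\subset V'_{T'}\subset V_T$. Then $V_T=V'_{T'}+V_T$, and hence $\Phi(V_T)\le\Phi(V'_{T'})\le\Phi(V')$. This proves the first assertion.

For (1), use the direct sum of two generators. In (2) the module is $\bigoplus_ggV$, so $V_T\cap sV_T=\bigoplus_{g\in T\cap sT}gV$. The sum $\sum_s|T\cap sT|$ counts the edges of $T$ and equals $|T|-1$. Hence $\Phi(V_T)=\lambda(V)$.
\end{proof}

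\begin{lem}\label{lem: subadditive}
If $Q_1\subset Q$ are finitely generated $R$-modules, then $\chi(Q)\le\chi(Q_1)+\chi(Q/Q_1)$.
\end{lem}

\begin{proof}
Let $V_1$ and $\overline V$ be generators of $Q_1$ and $Q/Q_1$. Fix $\varepsilon>0$ and a finite set $\Sigma_0\subset\Sigma$. Choose a finitely generated $\Lambda$-submodule $W\subset Q$ that maps onto $\overline V$.

The modules $L_s=(W+sW)\cap Q_1$, $s\in\Sigma_0\cup\{1\}$, have finite $\lambda$. By Lemma~\ref{lem: length}(2) there is a subtree $T$ such that $U=(V_1)_T$ satisfies $\lambda((L_s+U)/U)\le\varepsilon$ for all these $s$. Then $V=W+U$ is a generator of $Q$. Since $V\cap Q_1=L_1+U$, we have
\[\lambda(\overline V)+\lambda(U)\le\lambda(V)\le\lambda(\overline V)+\lambda(U)+\varepsilon.\]
For $s\in\Sigma_0$ we have $(V+sV)\cap Q_1=L_s+U+sU$, so
\[\lambda(V+sV)\le\lambda(\overline V+s\overline V)+\lambda(U+sU)+\varepsilon.\]
Now use the identity $\lambda(V\cap sV)=2\lambda(V)-\lambda(V+sV)$, together with its versions for $U$ and $\overline V$. We obtain
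\[\lambda(V\cap sV)\ge\lambda(\overline V\cap s\overline V)+\lambda(U\cap sU)-\varepsilon\qquad(s\in\Sigma_0).\]
For $s\notin\Sigma_0$ we only use $\lambda(V\cap sV)\ge\lambda(U\cap sU)$. As $\Phi(U)\le\Phi(V_1)$ by Lemma~\ref{lem: splitting}, it follows that
\[\chi(Q)\le\Phi(V)\le\Phi(V_1)+\lambda(\overline V)-\sum_{s\in\Sigma_0}\lambda(\overline V\cap s\overline V)+(|\Sigma_0|+1)\varepsilon.\]
Let $\varepsilon\to0$, let $\Sigma_0$ exhaust $\Sigma$, and take the infimum over $V_1$ and $\overline V$.
\end{proof}

The function $\chi$ behaves like an Euler characteristic and can be negative. We turn it into a dimension by maximising over quotients.

\begin{proof}[Proof of Theorem~\ref{thm: extension}]
For a finitely generated $R$-module $N$ put
\[\delta(N)=\sup\{\chi(Q)\mid Q\text{ is a quotient of }N\}.\]
If $V$ is a generator of $N$, then its image is a generator of each quotient. Hence $0\le\delta(N)\le\lambda(V)$. Passing to a quotient does not increase $\delta$.

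Let $N_1\subset N$ be finitely generated. Applying Lemma~\ref{lem: subadditive} to the image of $N_1$ in each quotient of $N$ gives $\delta(N)\le\delta(N_1)+\delta(N/N_1)$. Together with Lemma~\ref{lem: splitting}(1), this shows that $\delta$ is additive on direct sums. By Lemma~\ref{lem: splitting}(2) we have $\delta(R\otimes_\Lambda V)=\lambda(V)$.

For a finitely presented left module $P$ over $S\rtimes F=eRe$ define
\[\dim'P=\delta(Re\otimes_{eRe}P).\]
The tensor product is right exact, so $\dim'$ is additive on direct sums and satisfies~\eqref{eq: sylvester}. If $P$ is induced from a finitely presented $S$-module $P_0$, then $Re\otimes_{eRe}P=R\otimes_\Lambda(\Lambda e\otimes_SP_0)$. So $\dim'P=\dim P_0$ by Lemma~\ref{lem: length}(3). Thus $\dim'$ defines a rank function that extends $\rk$.

An automorphism as in the statement induces an automorphism of $R$ that fixes $e$, preserves $\Lambda$ and $\lambda$, and permutes the terms of the sum defining $\Phi$. Hence it preserves $\chi$, $\delta$ and $\dim'$.
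\end{proof}

Right-angled Artin groups are poly-free~\cite{hermiller-sunic}. The invariance statement in Theorem~\ref{thm: extension} lets us iterate the construction along a suitable series.

\begin{thm}\label{thm: existence}
Let $G$ be a subgroup of a finitely generated right-angled Artin group. For every probability measure preserving action of $G$ on $X$ and every field $K$, there is an adapted rank function on $\cA(X)\rtimes G$.
\end{thm}

\begin{proof}
We claim that an invariant rank function on a ring $S$ with an action of a right-angled Artin group $A$ extends to $S\rtimes A$. We argue by induction on the number of standard generators, the trivial group being clear.

Let $v$ be a standard generator. Let $A'$ be generated by the others, and let $C\le A'$ be generated by the neighbours of $v$. Comparing presentations shows that $A=F\rtimes A'$, where $F$ is free on the conjugates $gvg^{-1}$, $gC\in A'/C$. The group $A'$ permutes this basis. By Theorem~\ref{thm: extension} the rank function has an $A'$-invariant extension to $S\rtimes F$. By induction it extends further to $(S\rtimes F)\rtimes A'=S\rtimes A$.

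Now let $G\le A$. Let $\widetilde X$ be the coinduced $A$-space, that is, the space of $G$-equivariant maps $A\to X$ with the product measure. The formula $\rk(a)=\int\rank_Ka(x)\,dx$ defines an $A$-invariant rank function on $\cA(\widetilde X)$. By the claim it extends to $\cA(\widetilde X)\rtimes A$. Evaluation at $1$ is a $G$-equivariant measure preserving map $\widetilde X\to X$, so this ring contains $\cA(X)\rtimes G$. The restriction is adapted.
\end{proof}

\section{Invariance under measure equivalence}\label{sec: ME}

Let $\cR$ be a measure preserving countable Borel equivalence relation on a standard $\sigma$-finite measure space $(\Omega,m)$. We ignore null sets. An \emph{$\cR$-module} is a Borel bundle of countable $K$-vector spaces over $\Omega$ with a Borel linear action of $\cR$. These form an abelian category in which exactness is tested fibrewise. The constant bundle is denoted by $K$.

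A \emph{cell space} is a standard Borel space $E$ with a countable-to-one Borel map $\pi\colon E\to\Omega$. It carries the measure $m(D)=\int_\Omega|D\cap\pi^{-1}(\omega)|\,dm(\omega)$. Let $K[E]$ be the $\cR$-module whose fibre at $\omega$ has the basis $\{s\in E\mid\pi(s)\sim\omega\}$.

A morphism $K[E]\to M$ is the same as a Borel choice of an element of $M_{\pi(s)}$ for each $s\in E$. By the Lusin--Novikov theorem such choices lift along epimorphisms, so $K[E]$ is projective. A morphism $K[E]\to K[E']$ is a Borel matrix indexed by pairs of cells over the same class, with finitely many non-zero entries in each column. We call it a \emph{cell matrix} and write $a\colon E\to E'$.

Assume now that $X\subset\Omega$ has finite positive measure and meets every class, and that $\cR|_X$ is the orbit relation of a free action of $G$. An element $fg\in\cA(X)\rtimes G$ defines the cell matrix $X\to X$ that sends $x$ to $f(gx)\cdot gx$. In this way matrices over $\cA(X)\rtimes G$ become cell matrices. Assume further that $\cA(X)\rtimes G$ has an adapted rank function, and multiply it by $m(X)$ so that $\rk(1_U)=m(U)$.

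\begin{lem}\label{lem: cell rank}
The function $\rk$ extends to a function from cell matrices to $[0,\infty]$ that satisfies~\eqref{eq: axioms}, with equality for block diagonal matrices, and $\rk(1_E)=m(E)$. If $a\colon E\to E'$ and the sets $D_j$ increase to $E$, then $\rk(a1_{D_j})\to\rk(a)$.
\end{lem}

\begin{proof}
First consider cell spaces that are Borel subsets of $X\times\N$. Call $D\subset E$ \emph{good} for $a$ if it lies in finitely many copies of $X$ and $a1_D$ is given by a finite matrix over $\cA(X)\rtimes G$. Good sets are closed under Borel subsets and finite unions. Since $G$ and $K$ are countable and columns are finite, an increasing sequence of good sets exhausts $E$. For good sets $D\subset D'$ we have
\[0\le\rk(a1_{D'})-\rk(a1_D)\le m(D'\setminus D).\]
We define $\rk(a)$ as the supremum of $\rk(a1_D)$ over the good sets. By the inequality, it can be computed along any increasing exhaustion by good sets, and the last assertion follows.

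For a product $ab$, exhaust the source by sets $D$ that are good for $b$ and such that the non-zero rows of $b1_D$ lie in a set $D'$ that is good for $a$. Then $ab1_D=(a1_{D'})(b1_D)$ is a product of finite matrices, so $\rk(ab)\le\min\{\rk a,\rk b\}$. The statements on block matrices and on $1_E$ pass to the limit directly.

By the Lusin--Novikov theorem, every cell space has a Borel injection into $X\times\N$ that keeps each cell over its class. This injection preserves the measure, because $\cR$ does. Two such injections differ by an invertible cell matrix, so they give the same ranks.
\end{proof}

If $a\colon T\to E$ and $m(E)<\infty$, we put $\dim(\coker a)=m(E)-\rk a$. This is additive on direct sums. The next lemma shows that it depends only on the isomorphism class of the $\cR$-module $\coker a$.

\begin{lem}\label{lem: cokernel}
Let $a\colon T\to E$ and $a'\colon T'\to E'$, where $E$ and $E'$ have finite measure. If there is an epimorphism $\coker a\to\coker a'$, then $m(E)-\rk a\ge m(E')-\rk a'$.
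\end{lem}

\begin{proof}
By projectivity there are cell matrices $f,u,g,v$ with $fa=a'u$ and $fg+a'v=1_{E'}$. Then
\[\begin{pmatrix}1_E&0\\f&a'\end{pmatrix}\begin{pmatrix}a&g\\-u&v\end{pmatrix}=\begin{pmatrix}a&g\\0&1_{E'}\end{pmatrix}.\]
The first factor has rank $m(E)+\rk a'$. The right-hand side has rank at least $\rk a+m(E')$.
\end{proof}

Take a resolution of $K$ by countably generated free right $KG$-modules, of rank $r_k$ in degree $k$. Regard its differentials as cell matrices between disjoint unions of copies of $X$. Every class meets $X$ in one free $G$-orbit. So we obtain a projective resolution $P_*$ of the $\cR$-module $K$, and its $k$-th cell space has measure $r_k\,m(X)$. We write $m(P_k)$ for this measure.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
If one of the groups is finite, then so is the other, and the claim is clear. Passing to a subgroup of finite index multiplies both the Betti numbers and the covolume by the index. So we may assume that $G$ and $H$ are infinite and RFRS, and that $G$ lies in a right-angled Artin group. Both groups are finitely generated, since $n\ge1$.

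Replace $\Omega$ by $\Omega\times\widehat G\times\widehat H$. This does not change the covolumes, and $G\times H$ now acts freely. Let $\cR$ be the orbit relation of this action. Let $X$ be a fundamental domain of $H$, and let $Y$ be one of $G$. Then $\cR|_X$ is the orbit relation of the free action of $G$ on $X\cong\Omega/H$, which has $\widehat G$ as a factor. The same holds for $H$, $Y\cong\Omega/G$ and $\widehat H$.

Theorem~\ref{thm: existence} for the action of $G$ on $X$, followed by Lemma~\ref{lem: cell rank}, provides a rank for all cell matrices. Matrices over $\cA(Y)\rtimes H$ are cell matrices too, and $\rk/m(Y)$ is an adapted rank function on that ring. So Proposition~\ref{prop: unique} applies to both groups.

Choose free resolutions over $KG$ and $KH$ that are finitely generated in degrees $\le n$. Let $P_*$ and $Q_*$ be the resulting resolutions of the $\cR$-module $K$. By Proposition~\ref{prop: unique}, the rank of each differential of $P_*$ in degree $\le n$ is $m(X)$ times its rank over $\cD_G$. By the last assertion of Lemma~\ref{lem: cell rank} this also holds in degree $n+1$. Hence, for $k\le n$,
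\begin{equation}\label{eq: betti}
m(X)\,\beta_k^K(G)=m(P_k)-\rk d_k-\rk d_{k+1}.
\end{equation}
With $Z_k^P=\coker d_{k+1}$ we get
\[m(X)\sum_{j\le k}(-1)^{k-j}\beta_j^K(G)=\dim Z_k^P-m(P_{k-1})+m(P_{k-2})-\cdots.\]
The same formula holds for $Y$, $H$ and $Q_*$. Schanuel's lemma gives an isomorphism of $\cR$-modules
\[Z_k^P\oplus Q_{k-1}\oplus P_{k-2}\oplus\cdots\cong Z_k^Q\oplus P_{k-1}\oplus Q_{k-2}\oplus\cdots.\]
By Lemma~\ref{lem: cokernel} both sides have the same dimension. So the two alternating sums agree for every $k\le n$. Therefore $m(X)\beta_k^K(G)=m(Y)\beta_k^K(H)$, which is the assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: morse}]
We make the same reductions for $G$ and replace $\Omega$ by $\Omega\times\widehat G$, on which $G\times H$ acts freely. Formula~\eqref{eq: betti} holds as before. Let $Q_*$ come from the given resolution over $KH$.

There are chain maps $f\colon P_*\to Q_*$ and $g\colon Q_*\to P_*$ and a homotopy $h$ with $1=gf+dh+hd$. Taking ranks in degree $n$ gives
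\[m(P_n)\le m(Q_n)+\rk d_{n+1}+\rk d_n.\]
Thus $m(X)\beta_n^K(G)\le r\,m(Y)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor: fibring}]
Let $\Omega$ be a coupling of $G$ with $H$. After passing to a subgroup of finite index, there is an epimorphism $\psi\colon H\to\Z$ whose kernel $N$ is of type $\FP_n(K)$. Fix a free resolution over $KN$ with finite ranks $r_k$ for $k\le n$.

The subgroup $H_j=\psi^{-1}(j\Z)$ is a semidirect product $N\rtimes\Z$. A mapping cone gives a free resolution over $KH_j$ of rank $r_k+r_{k-1}$ in degree $k$, whereas $m(\Omega/H_j)=j\,m(\Omega/H)$. Letting $j\to\infty$ in Theorem~\ref{thm: morse} shows that $\beta_k^K(G)=0$ for $1\le k\le n$. Also $\beta_0^K(G)=0$, since $G$ is infinite. Now apply Theorem~\ref{thm: kielak}(2) to a RFRS subgroup of finite index.
\end{proof}

\begin{rem}
Gaboriau's lower bound for the cost also holds over every field. Let $G$ be an infinite finitely generated RFRS subgroup of a right-angled Artin group. Then every free probability measure preserving action of $G$ on a space $X$ has cost at least $1+\beta_1^K(G)$.

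Indeed, taking the product with $\widehat G$ does not increase the cost, so we may assume that $\widehat G$ is a factor of $X$. A graphing is a cell space $E$ whose measure is its cost, and $K[E]$ maps onto the kernel of $K[X]\to K$. For a resolution with $P_0=K[X]$ this kernel is $Z_1^P$, which has dimension $1+\beta_1^K(G)$. The claim follows from Lemma~\ref{lem: cokernel}.
\end{rem}

\begin{rem}\label{rem: limits}
Specialness of $G$ was used only to obtain an adapted rank function. Theorem~\ref{thm: main} therefore holds for any two finitely generated RFRS groups of type $\FP_n(K)$ whenever such a function exists for the action on $X$ in the proof.

Some hypothesis is needed for existence. For a free action, an adapted rank function is positive on every non-zero element of $KG$, as one sees by cutting down to a small set. If $ab=1$, then the idempotent $1-ba$ has rank zero, and so $ba=1$. Hence no adapted rank function exists over $\F_2$ for the group with a non-directly finite group algebra announced in~\cite{openai}.

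The invariant measure is essential to our argument as well. Two groups that act properly and cocompactly by isometries on the same proper metric space are measure equivalent, so Theorem~\ref{thm: main} covers the coarse equivalences that arise in this way. A general coarse equivalence only yields a topological coupling, which need not have an invariant measure. In~\cite{sauer-schroedl} this causes no harm, because square integrability is a coarse notion. We have no replacement for it in characteristic $p$, and we leave open whether the vanishing of $\beta_n^{\F_p}$ is a coarse invariant of virtually special groups.
\end{rem}

\end{document}
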